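\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\A{{\bf A}}
\def\E{{\bf E}}
\def\Kn{K3^{[n]}}
\def\Co{{\rm Co}_0}
\def\rk{{\rm rk}\,}
\def\pf{\noindent{\bf Proof:\ }}
\def\qed{\hfill$\Box$\medskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand\theintrothm{\Alph{introthm}}

\title{Finite group actions on hyperk\"ahler manifolds\\ of type $\Kn$ and their deformation classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We classify, up to deformation, the finite symplectic group actions on hyperk\"ahler manifolds of type $\Kn$ for every $n\geq 2$. There are exactly $97$ non-rigid actions if $n\equiv 2 \pmod 3$ and exactly $82$ otherwise, and $82$ of them come from K3 surfaces. The rigid actions are parametrized by ideal classes of quaternion orders and satisfy an explicit mass formula. For $n=2$ we prove a conjecture of H\"ohn and Mason and find exactly $243$ classes. For all $n$ in an arithmetic progression, we also determine the finite groups of automorphisms without assuming that they are symplectic.
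\end{abstract}

\tableofcontents

\section{Introduction}

A compact hyperk\"ahler manifold $X$ has \emph{type $\Kn$} if it is a deformation of the Hilbert scheme $Y^{[n]}$ of a K3 surface $Y$. We always assume $n\geq 2$. An automorphism of $X$ is \emph{symplectic} if it fixes the holomorphic $2$-form. Two pairs $(X,G)$, where $G$ is a finite group of symplectic automorphisms, are \emph{deformation equivalent} if they are joined by a chain of families with a fiberwise group action. We call an action \emph{natural} if it is deformation equivalent to the action on $Y^{[n]}$ of a group of symplectic automorphisms of $Y$.

\medskip

Mukai \cite{Mu} identified the finite symplectic groups of K3 surfaces with the subgroups of the Mathieu group $M_{23}$ that have five or more orbits on $24$ points, and Hashimoto \cite{Ha} classified their actions. For $n=2$, H\"ohn and Mason \cite{HM} showed that the groups are the subgroups of $M_{23}$ with four or more orbits and the subgroups of $3^{1+4}{:}2.2^2$ and $3^4{:}A_6$. They found at least $243$ deformation classes.

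For general $n$, put $L=H^2(X,\Z)$. By work of Mongardi \cite{Mon-K3n}, Huybrechts \cite{Huy} and Fu, Wang and Zheng \cite{FWZ1}, $G$ can be regarded as a subgroup of the Conway group $\Co$ in such a way that its coinvariant lattices in $L$ and in the Leech lattice $\Lambda$ agree up to sign. Fu, Wang and Zheng \cite{FWZ2} recently proved Mongardi's conjecture describing the subgroups which arise for \emph{some} $n$. These results do not say in how many ways a group can act. Mongardi \cite{Mon-nat} gave a numerical criterion for an action to be natural, and Kamenova, Mongardi and Oblomkov \cite{KMO} proved that symplectic involutions are natural. For $n=3$, Billi, Muller and Wawak \cite{BMW} classified the finite symplectic birational actions that are trivial on the discriminant group.

\medskip

We determine the actions themselves, in every dimension. The classification is given by the next three theorems.

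\begin{introthm}\label{thmA}
Let $G$ be a finite group of symplectic automorphisms of a manifold of type $\Kn$. Up to conjugacy in $\Co$, exactly one of the following holds:
\begin{itemize}
\itemsep0em
\item[(a)] $G$ is a subgroup of $M_{23}$ with at least five orbits, and the action is natural;
\item[(b)] $G$ is a subgroup of $M_{23}$ with four orbits, which has no element of order $15$, $14$, $11$ if $n-1$ is divisible by $5$, $7$, $11$ respectively;
\item[(c)] $n\equiv 2 \pmod 3$, and $G$ is a subgroup of $3^{1+4}{:}2.2^2$ or $3^4{:}A_6$ containing an element of Frame shape $3^9/1^3$;
\item[(d)] $n\equiv 3$ or $4\pmod 5$, and $G$ is a subgroup of $5^{1+2}{:}4$ containing an element of Frame shape $5^5/1$.
\end{itemize}
Conversely, all of these groups occur for the stated values of $n$.
\end{introthm}

Call an action \emph{rigid} if the invariant lattice $L^G$ has rank $3$, or equivalently if $\Lambda^G$ has rank~$4$. Such an action deforms only along its twistor family. In all counts we include the trivial group.

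\begin{introthm}\label{thmB}
A non-rigid action is determined up to deformation by $n$ and the conjugacy class of $G$ in $\Co$. There are exactly $97$ non-rigid deformation classes if $n\equiv 2\pmod 3$, and exactly $82$ otherwise. For $n=2$, the total number of deformation classes is exactly $243$.
\end{introthm}

H\"ohn and Mason obtained the number $243$ conditionally on their Conjecture~7.2. We prove this conjecture as well (Proposition~\ref{conj}).

For a rigid action, $Q(x)=(x,x)/2$ is a positive-definite ternary form on $L^G$. We will see that its genus depends only on $\Lambda_G$ and $n$. Let $t$ be the number of primes dividing all values of $Q$. For a prime $p$ at which $Q$ is degenerate, put $e_p=1$ if $Q$ mod $p$ is a product of two independent linear forms over $\F_p$, put $e_p=-1$ if it is irreducible over $\F_p$, and put $e_p=0$ otherwise. Let $w(X,G)$ be the order of the normalizer of $G$ in the group of isometries of $L$ acting trivially on $L^*/L$.

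\begin{introthm}\label{thmC}
Let $G\subseteq \Co$ occur in Theorem~\ref{thmA} for a given $n$, and assume $\rk\Lambda^G=4$. Let $\Delta=(n-1)\det\Lambda_G$ and let $H$ be the normalizer of $G$ in $O(\Lambda_G)$. Then
$$\sum_{(X,G)}\frac{1}{w(X,G)}\ =\ \frac{2^t\,\Delta}{24\,|H|}\ \prod_{p\mid\Delta}\frac{1-p^{-2}}{1-e_p\,p^{-1}},$$
where the sum runs over the deformation classes with $(L_G(-1),G)\cong(\Lambda_G,G)$. The total number of deformation classes of finite symplectic actions in type $\Kn$ is $n^{1+o(1)}$.
\end{introthm}

For suitable $n$ we can also remove the hypothesis that $G$ is symplectic. The finite automorphism groups of K3 surfaces were classified by Brandhorst and Hofmann \cite{BH}, so the following list is explicit.

\begin{introthm}\label{thmD}
There is an integer $N_0$ such that for each $n\geq 2$ with $n\equiv 1\pmod{N_0}$, the following conditions on a finite group $G$ are equivalent:
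\begin{itemize}
\itemsep0em
\item[(i)] $G$ acts faithfully and holomorphically on a manifold of type $\Kn$;
\item[(ii)] $G$ has such an action on a manifold of type $K3^{[k]}$ for every $k\geq 2$;
\item[(iii)] $G$ has such an action on a K3 surface, or $G$ is isomorphic to a subgroup of $M_{23}$ with at least four orbits and no element of order greater than $8$.
\end{itemize}
\end{introthm}

The subgroups of $M_{23}$ in (iii) also appear in the work of Dolgachev and Keum \cite{DK} on K3 surfaces in positive characteristic. We do not classify the non-symplectic groups for the other values of $n$; see \cite{Wa} for results when $n=2$. Nor do we give a closed formula for the unweighted number of rigid classes.

\smallskip

The classification rests on a splitting property. Recall that $L$ is the orthogonal complement of a vector $v$ of norm $2n-2$ in the Mukai lattice $\Gamma$.

\begin{introthm}\label{thmE}
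For every finite symplectic action there is a $G$-invariant vector $w\in\Gamma$ with $(v,w)=1$. Equivalently, $L_G\oplus\Z v$ is primitive in $\Gamma$.
\end{introthm}

The theorem of \cite{FWZ2}, which we use, amounts to saying that $\Gamma^G$ contains \emph{some} vector of divisibility one. Theorem~\ref{thmE} says that $v$ is such a vector. For $n=2$ this was found by a computer search in \cite{HM}, Section~8.

\medskip

The idea of excluding a glueing by producing a wall from a short vector of $L_G^*$ is due to Mongardi (\cite{Mon-K3n}, Section~4); compare also \cite{FWZ2}. We reduce to $p$-groups and find the short vectors by averaging over a subcode of the Golay code. The uniqueness statements use strong approximation in the manner of Miranda and Morrison \cite{MM}. We rely on the tables of \cite{HM} and \cite{Ha}, but no further machine computation is needed. Table numbers refer to the arXiv version of \cite{HM}.

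\medskip

Section~\ref{background} collects the results we quote. Section~\ref{short} constructs the short vectors, and Section~\ref{geometric} deduces Theorem~\ref{thmE}. Theorems~\ref{thmA}, \ref{thmB} and~\ref{thmC} are proved in Section~\ref{actions}, and Theorem~\ref{thmD} in Section~\ref{nonsymp}.


\section{Background on $\Kn$}\label{background}

\subsection{Integral lattices}

For an even lattice $K$ we write $x^2=(x,x)$ for the norm, $A_K=K^*/K$ for the discriminant group, and $O_0(K)$ and $\overline{O}(K)$ for the kernel and image of $O(K)\to O(A_K)$. If $G$ acts on $K$, then $K^G$ is the invariant lattice and $K_G=(K^G)^\perp$ the coinvariant lattice. A lattice together with a group of isometries is a \emph{group lattice}. If $M$ is primitive in an even unimodular lattice with complement $K$, then the projections of that lattice are $M^*$ and $K^*$, and they identify $A_M$ with $A_K$ \cite{Nik-forms}.

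Put $K_p=K\otimes\Z_p$. Let $\overline{K}_p$ be the quotient of $K/pK$ by the radical of the bilinear form, and let
$$\alpha_p(K)=\dim \overline{K}_p=\rk K-\dim A_K/pA_K.$$
This is the rank of the unimodular Jordan component of $K_p$.

We often use \emph{Witt's theorem over $\Z_p$}: an isometry between primitive sublattices of an even unimodular $\Z_p$-lattice extends to the whole lattice. This includes $p=2$ (\cite{Kn}, Section~4).

Let $\A$ be the ring of finite adeles. Let $\theta=(\det,{\rm spin})$, normalized so that the reflection in $x$ has image $(-1,x^2/2)$. Over $\Q_p$ it takes values in $\Theta_p=\{\pm1\}\times\Q_p^\times/\Q_p^{\times2}$. Let $\Theta_p^0$ be the subgroup defined by the units, let $\Theta_\A$ be the restricted product, and put $\Theta_\Q=\{\pm1\}\times\Q^\times/\Q^{\times 2}$. If $\rk K\geq 3$, then $\theta:O(K\otimes\A)\to\Theta_\A$ is surjective. If $K$ is also indefinite, so is $\theta:O(K\otimes\Q)\to\Theta_\Q$ (\cite{OM}, 91:6, 92:5, 101:8).

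\begin{lem}\label{adelic}
Let $M$ be a nondegenerate primitive sublattice of an indefinite even unimodular lattice $\Gamma$, and put $K=M^\perp$. Let $\mathcal L$ be the set of even unimodular lattices on $\Gamma\otimes\Q$ containing $M$ primitively.
\begin{itemize}
\itemsep0em
\item[(a)] $O(K\otimes\A)$ is transitive on $\mathcal L$, and the stabilizer of $\Gamma$ is $\prod_pO_0(K_p)$.
\item[(b)] The $O(K\otimes\Q)$-orbits on $\mathcal L$ correspond to the $O(\Gamma)$-orbits of primitive embeddings $M\to\Gamma$, with the same stabilizers.
\item[(c)] Suppose that $K$ is indefinite of rank at least $3$ and $h$, $h'\in O(K\otimes\A)$. If $\theta(h^{-1}h')$ lies in $\Theta_\Q\cdot\prod_p\theta(O_0(K_p))$, then $h\Gamma$ and $h'\Gamma$ are in the same $O(K\otimes\Q)$-orbit.
\end{itemize}
\end{lem}
\pf All members of $\mathcal L$ are isometric to $\Gamma$. So (a) follows from Witt's theorem over $\Z_p$, and (b) from Witt's theorem over $\Q$. In (c) we may arrange that $\theta(h)=\theta(h')$. Then $h'h^{-1}$ lifts to the adelic spin group. By strong approximation (\cite{OM}, 104:4) it is the product of a rational element and an element stabilizing $h\Gamma$. \qed

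\begin{lem}\label{unique}
In Lemma~\ref{adelic}~(c), assume that $\alpha_p(K)\geq2$ for all primes $p$ other than a prime $q$, and that one of the following holds:
\begin{itemize}
\itemsep0em
\item[(i)] $q\equiv 3\pmod 4$;
\item[(ii)] $q=5$ and $K_5$ contains a vector of norm $4$;
\item[(iii)] $q=2$ and $K_2$ contains a vector of norm $\equiv 6\pmod{16}$.
\end{itemize}
Then the primitive embedding of $M$ is unique up to $O(\Gamma)$, and $\overline{O}(K)=O(A_K)$.
\end{lem}
\pf If $x\in K_p$ and $x^2/2$ is a unit, the reflection in $x$ lies in $O_0(K_p)$. For $p\neq q$ every unit has this form, so $\theta(O_0(K_p))\supseteq\Theta_p^0$. In each of the three cases, $\Theta_q^0$ is generated by the images of such reflections and the four elements $(\pm1,\pm1)$ of $\Theta_\Q$. Since $\Theta_\A=\Theta_\Q\cdot\prod_p\Theta^0_p$, uniqueness follows from Lemma~\ref{adelic}.

Now change the glueing of $M$ and $K$ by some $\gamma\in O(A_K)$. By uniqueness, the two unimodular lattices are related by an isometry which is the identity on $M$. Its restriction to $K$ induces $\gamma$. \qed

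\subsection{Automorphisms of $\Kn$}

From now on $m=n-1$, and $\Gamma=U^4\oplus E_8(-1)^2$ is the Mukai lattice. For $X$ of type $\Kn$ there is a primitive embedding $L=H^2(X,\Z)\to\Gamma$, canonical up to $O(\Gamma)$ and compatible with parallel transport. Its image is $v^\perp$ for a primitive vector $v$ of norm $2m$ (\cite{Mar}, Section~9).

We call $a\in\Gamma$ a \emph{wall vector} if
$$a^2\geq-2,\qquad 0\leq(a,v)\leq m,$$
and the projection $\bar a$ of $a$ to $v^\perp\otimes\Q$ has negative norm. The next statement combines the global Torelli theorem, in the form given in \cite{Mar}, with the description of the K\"ahler cone in \cite{BM}, Theorem~12.1, \cite{BHT} and \cite{Mon-wall}.

\begin{thm}\label{torelli}
(a) An isometry $H^2(X,\Z)\to H^2(X',\Z)$ is induced by an isomorphism if, and only if, it extends to $\Gamma$, respects the Hodge structures and maps some K\"ahler class to a K\"ahler class. The isomorphism is unique.

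(b) An orthonormal triple $(\omega_1,\omega_2,\omega_3)$ in $v^\perp\otimes\R$ comes from a manifold with K\"ahler class $\omega_1$ and holomorphic $2$-form $\omega_2+i\omega_3$ if, and only if, no wall vector is orthogonal to all three vectors.
\end{thm}

We call a subgroup $G\subseteq\Co$ \emph{allowed} if $\rk\Lambda^G\geq4$ and $\alpha_p(\Lambda^G)\geq1$ for all $p$. The second condition says that the bilinear form on $\Lambda^G$ is not divisible by any prime. Hence subgroups of allowed groups are allowed.

\begin{thm}[\cite{Mon-K3n}, \cite{Huy}, \cite{FWZ1}, \cite{FWZ2}]\label{conway}
A finite symplectic group $G$ acts trivially on $A_L$, and so acts on $\Gamma$ fixing $v$. There is an embedding of $G$ onto an allowed subgroup of $\Co$ such that $(L_G(-1),G)\cong(\Lambda_G,G)$.
\end{thm}

The following argument is standard; cf.\ \cite{Mon-nat}.

\begin{prop}\label{pairs}
Deformation classes of finite symplectic actions correspond bijectively to $O(\Gamma)$-orbits of pairs $(G,v)$ with these properties: $v$ is primitive of norm $2m$; $G\subseteq O(\Gamma)$ is finite and fixes $v$; $\Gamma_G$ is negative-definite; and $(\Gamma_G\oplus\Z v)\otimes\Q$ contains no wall vector.
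\end{prop}
\pf An action has an invariant K\"ahler class, so it gives such a pair by Theorem~\ref{torelli}~(b). The orbit of the pair is constant in families.

Conversely, fix $(G,v)$. The positive-definite $3$-spaces in $L^G\otimes\R$ form a connected manifold. A wall vector $a$ is not orthogonal to $L^G$, so the $3$-spaces orthogonal to $a$ form a submanifold which is empty or of codimension $3$. These submanifolds are locally finite, because $\bar a\in L^*$ and $\bar a^2\geq-2-m/2$. Their complement is therefore nonempty and connected.

By Theorem~\ref{torelli}, an orthonormal basis of a $3$-space in the complement determines a unique pair $(X,G)$. Nearby triples come from the $G$-fixed part of the Kuranishi family of $X$, so the deformation class is locally constant. The space of triples has two components. They are interchanged by $-1\in O(\Gamma)$, and so give the same class. \qed

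\subsection{Allowed subgroups of $\Co$}

\begin{prop}[H\"ohn and Mason \cite{HM}]\label{list}
Up to conjugacy, an allowed group is of exactly one of the following kinds:
\begin{itemize}
\itemsep0em
\item[] \emph{Mathieu type:} a subgroup of $M_{23}$ with at least four orbits;
\item[] \emph{type $3$:} a subgroup of $3^{1+4}{:}2.2^2$ or $3^4{:}A_6$ with an element of Frame shape $3^9/1^3$;
\item[] \emph{type $5$:} a subgroup of $5^{1+2}{:}4$ with an element of Frame shape $5^5/1$.
\end{itemize}
All of these groups are allowed. There are $97$ classes with $\rk\Lambda^G\geq5$, and their group lattices $(\Lambda_G,G)$ are pairwise nonisomorphic. Of these, $15$ are of type $3$. The other $82$ are of Mathieu type and give the coinvariant group lattices of K3 surfaces.
\end{prop}
\pf By Table~1 of \cite{HM}, an element generating an allowed group is either admissible in the sense of that paper or has a power of Frame shape $5^5/1$. If $G$ contains an element $g$ of this shape, then $\Lambda^G=\Lambda^g$ has rank $4$ and discriminant group $5^3$, and its stabilizer is $5^{1+2}{:}4$ (loc.\ cit., Theorem~3.2). Otherwise $G$ is admissible, and the assertions are contained in Theorem~6.1 and Tables~12--14 of \cite{HM}. \qed


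\section{Short vectors in coinvariant lattices}\label{short}

This section is devoted to the following result.

\begin{thm}\label{shortthm}
Let $P$ be a $p$-subgroup of $M_{23}$ with at least four orbits, or a group of order $p=3$ or $5$ generated by an element of Frame shape $3^9/1^3$ or $5^5/1$. Then every subgroup of order $p$ in $A_{\Lambda_P}$ has a nonzero element represented by a vector of norm at most $4$.
\end{thm}

\subsection{Subgroups of $M_{23}$}

Let $\mathcal C$ be the Golay code, and let $N=\{w\in\Z^{24}\mid w \bmod 2\in\mathcal C\}$ with the form $\frac12\sum w_iw_i'$. This is the Niemeier lattice with root system $A_1^{24}$. Its coinvariant lattice $N_P$ consists of the vectors with sum zero on each orbit of $P$. Since $P$ fixes a coordinate, the usual description of the Leech lattice (\cite{CS}, Chapter~4) shows that $\Lambda_P\cong N_P$. Thus $\Lambda_P^*=\pi(N)$, where $\pi$ subtracts from each coordinate the mean over its orbit.

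Fix $w\in N$. The numbers $2\,\pi(w')^2$ for $w'\in w+N_P$ are congruent to each other modulo $4$. We want one of them to be at most $8$.

Let $\mathcal C_0$ be the subcode of words meeting each orbit evenly, and let $c\in\mathcal C_0$. For an orbit $O$ of length $l$, write $\sum_{i\in O}w_i=lr+s$ with $0\leq s<l$, and set
$$\epsilon_i=(-1)^{w_i+c_i-r}\quad(i\in O),\qquad k=\#\{i\in O\mid\epsilon_i=-1\}.$$
Then $k\equiv s\pmod 2$. We define $w'$ on $O$ as follows. If $k\geq s$, let $w_i'-r$ be $\pm1$ at the $k$ points with $\epsilon_i=-1$, with sum $s$, and $0$ elsewhere. If $k<s$, let $w'_i-r$ be $1$ at these $k$ points, $2$ at $(s-k)/2$ further points, and $0$ elsewhere. Then $w'-w$ has zero orbit sums and reduces to $c$ modulo $2$, so it lies in $N_P$. Moreover,
\begin{equation}\label{cost}
2\,\pi(w')^2=F(c):=\sum_Of_O,\qquad f_O=s-\frac{s^2}{l}+|k-s|.
\end{equation}
Fixed points contribute $0$. We now choose $c$ uniformly at random in $\mathcal C_0$, and write $\E$ for the expectation.

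\begin{lem}\label{indep}
If a set $I$ of at most three points is not $P$-invariant, then $\E\prod_{i\in I}\epsilon_i=0$.
\end{lem}
\pf Otherwise $I$ lies in $\mathcal C_0^\perp$, which is spanned by $\mathcal C$ and the orbits. Then for each $g\in P$, the word $I+gI$ lies in $\mathcal C$ and has weight at most $6$. So it is zero. \qed

Consequently, $k$ has mean $l/2$ if $l\geq2$, variance $l/4$ if $l\geq 3$, and third central moment $0$ if $l\geq4$. In particular, $\E f_O=l/2$ if $s=0$ and $l\geq2$. The lemma also has the following consequence.

\begin{itemize}
\item[$(*)$] Let $i$ lie in an orbit $O$ with $l\geq2$ and $s=0$. Conditioning on $\epsilon_i=1$ lowers $\E f_O$ by $1/2$ if $l>2$, and by $1$ if $l=2$. It does not change the first two moments of $k$ on any other orbit.
\end{itemize}

\begin{lem}\label{oddorbit}
If $l$ is odd, $3\leq l\leq11$ and $s\neq0$, then $\E f_O\leq l/2-1/l$.
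\end{lem}
\pf By the symmetry $(s,k)\mapsto(l-s,l-k)$ we may assume $s<l/2$. We have
$$\E f_O=l/2-s^2/l+2\,\E\max(s-k,0).$$
For $s=1$ the last term vanishes. For $s=2$ it is four times the probability that $k=0$. The nonnegative variable $(k-l/2)^2(l-k)$ has mean $l^2/8$ and equals $l^3/4$ at $k=0$. So this probability is at most $1/(2l)$, and $\E f_O\leq l/2-2/l$.

For $s\geq3$ we use $\E|k-s|\leq((l/2-s)^2+l/4)^{1/2}$, which needs only two moments. For $(l,s)=(7,3)$, $(9,3)$, $(9,4)$, $(11,3)$, $(11,4)$, $(11,5)$ it bounds $\E f_O$ by $3.13$, $4.13$, $3.81$, $5.19$, $4.79$, $4.46$ respectively. \qed

Assume now that $\pi(w)$ has order $p$ in $A_{\Lambda_P}$.

\paragraph{Case 1.} $p$ is odd. Then $F\equiv4j/p\pmod 4$ for an integer $1\leq j\leq p$, and it suffices to find $c$ with $F(c)<8+4j/p$. Passing to a multiple of $w$ multiplies $j$ by a square modulo $p$. So we may assume that $j\geq3$ for $p=5$, that $j\in\{4,6,7\}$ for $p=7$, and that $j\geq9$ for $p=11$. The possibilities for $P$, with the bounds coming from $\E f_O\leq l/2$, are:
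$$\begin{array}{l|ccccc}
|P| & 3 & 9 & 5 & 7 & 11\\ \hline
\mbox{orbit lengths} & 1^63^6 & 1^33^49 & 1^45^4 & 1^37^3 & 1^211^2\\
\E F\leq & 9 & 21/2 & 10 & 21/2 & 11
\end{array}$$
The bound is less than $8+4j/p$, except when $(|P|,j)=(7,4)$ or $(9,1)$.

If $(|P|,j)=(7,4)$, then (\ref{cost}) gives $\sum_O s^2\equiv5\pmod 7$. This is not a square, so at least two orbits have $s\neq0$. Hence $\E F\leq 21/2-2/7<8+16/7$.

If $(|P|,j)=(9,1)$, we read $9F$ modulo $9$. This shows that $3\mid s$ on the orbit of length $9$, and that exactly two orbits of length $3$ have $s\neq0$. Let $O_1$ be an orbit of length $3$ with $s=0$. If $s\neq0$ on the long orbit, we apply $(*)$ to $O_1$ and obtain a conditional expectation of at most
$$21/2-2/3-1/9-1/2<8+4/3.$$
If $s=0$ on the long orbit, then every $f_O$ is an affine function of $k$. We condition on $\epsilon_i=1$ for two points of $O_1$. This forces $f_{O_1}=0$, and by Lemma~\ref{indep} it does not change the mean of $k$ on the other orbits. The conditional expectation is $21/2-2/3-3/2<8+4/3$.

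\paragraph{Case 2.} $p=2$. Then $2(w-\pi(w))\in N$. So $s\in\{0,l/2\}$ on each orbit, and the union $d$ of the orbits with $s\neq0$ is a codeword. The number $\varphi$ of fixed points of $P$ is even and positive. Hence $|d|\in\{0,8,12,16\}$. By (\ref{cost}), $F$ is an integer congruent to $|d|/4$ modulo $2$.

Let $O\subseteq d$. If $l=2$, then $f_O=1/2$. If $l\geq4$, then $|k-s|\leq(k-s)^2/2$ because $k-s$ is even, and so $\E f_O\leq3l/8$. Therefore
$$\E F\leq(24-\varphi)/2-|d|/8.$$
We claim that
\begin{equation}\label{two}
\min F\leq 41/4-|d|/8.
\end{equation}
This is clear if $\varphi\geq4$. If $\varphi=2$, there is an orbit $O_2$ of length $2$, since $4\nmid22$. If $O_2\not\subseteq d$, we gain $1$ by $(*)$. If $O_2\subseteq d$, it contributes $1/4$ less than $3l/8$, and we gain at least another $1/2$ by applying $(*)$ to a non-fixed point outside $d$. This proves (\ref{two}).

For $|d|=12$ we get $\min F<9$. For $|d|=8$ or $16$ we get $\min F<10$, and $F$ is even. So $\min F\leq8$ in these cases.

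Finally, let $d=\emptyset$. Then $F$ is even and counts the points with $\epsilon_i=-1$, and we must show $\min F<10$. If $\varphi\geq4$, then $(*)$ gives $\min F\leq19/2$. If $\varphi=2$, we condition on $\epsilon_i=\epsilon_{i'}=1$, where $i\in O_2$ and $i'$ is a non-fixed point outside $O_2$. The product of the signs over an invariant set is $1$. So by Lemma~\ref{indep}, the conditional mean $\E\,\epsilon_h(1+\epsilon_i)(1+\epsilon_{i'})$ of each $\epsilon_h$ is nonnegative. At three of the $22$ non-fixed points the sign is now certainly $1$. Hence $\min F\leq19/2$ again.

This proves Theorem~\ref{shortthm} for subgroups of $M_{23}$.

\subsection{The two $\mathcal S$-lattices}

Let $P=\langle g\rangle$, where $g$ has Frame shape $3^9/1^3$ or $5^5/1$. Then $\Lambda^P$ is $E_6^*(3)$ or $A_4^*(5)$, with $54$ or $10$ vectors of norm $4$. Its setwise stabilizer in $\Co$ induces the full isometry group $2\times W(E_6)$ or $2\times S_5$ (\cite{Cu}; \cite{HM}, Section~3). This group acts on $A_{\Lambda^P}$ as the full orthogonal group $O_5(3)$ or $O_3(5)$. It therefore has three orbits on the subgroups of order $p$, according as the quadratic form of a generator is zero, a nonzero square or a nonsquare.

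Let $n_j$ be the number of minimal vectors $\lambda\in\Lambda$ whose projection to $(\Lambda^P)^*$ has norm $2j/p$. If $0<j<2p$, the projection $y$ of $\lambda$ to $\Lambda_P^*$ has norm less than $4$ and represents a nonzero class. The orbit of the subgroup it generates is determined by the Legendre symbol $(\frac jp)$. So we must show that each value of the symbol occurs for some $0<j<2p$ with $n_j>0$.

If $y\neq0$, the vectors $y-g^iy$ for $0<i<p$ are nonzero elements of $\Lambda$, and their norms add up to $2p\,y^2$. Hence $y^2\geq2(p-1)/p$, that is, $n_j=0$ for $p+1<j<2p$. The minimal vectors form a spherical $11$-design (\cite{CS}, \cite{Ve}). With $\rho=\rk\Lambda^P$, this gives
$$\sum_jn_j\Bigl(\frac j{2p}\Bigr)^e=196560\,\prod_{i=0}^{e-1}\frac{\rho+2i}{24+2i}\qquad(0\leq e\leq5).$$
Since $n_{2p}=54$ or $10$, we can compute $b_e=\sum_{j<2p}\binom jen_j$ for $e\leq5$.

For $p=3$ we find $(b_1,b_2,b_3,b_4)=(294516,\,123930,\,19440,\,0)$. Thus $n_1=104976$, $n_2=65610$ and $n_3=19440$.

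For $p=5$ we find $(b_3,b_4,b_5)=(90000,\,22500,\,3000)$. Thus
$$n_5=3000-6n_6,\qquad n_4=7500+15n_6,\qquad n_3=30000-20n_6.$$
In particular $n_6\leq500$, so $n_3$ and $n_4$ are positive. The vectors of norm $12$ in $A_4$ are the permutations of $\pm(3,-1,-1,-1,0)$, and they form one orbit of length $40$. So $40\mid n_6$, whence $n_6\neq500$ and $n_5>0$. The proof of Theorem~\ref{shortthm} is complete. \qed


\section{Geometric conditions}\label{geometric}

\noindent{\bf Proof of Theorem~\ref{thmE}:}
The two formulations are equivalent because $\Gamma/\Gamma_G\cong(\Gamma^G)^*$ and $\Gamma_G=L_G$. Suppose that $(v,\Gamma^G)\subseteq p\Z$ for a prime $p$. We first find a subgroup $P\subseteq G$ as in Theorem~\ref{shortthm} with $(v,\Gamma^P)\subseteq p\Z$.

Assume that $G$ contains an element $g$ of order $p$ and Frame shape $3^9/1^3$ or $5^5/1$, and put $P=\langle g\rangle$. Then $\alpha_p(\Gamma^P)=\alpha_p(\Lambda^P)=1$. Since $p\mid v^2$, the vector $v$ lies in the radical of $\Gamma^P/p\Gamma^P$, as required.

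Otherwise let $P$ be a Sylow $p$-subgroup of $G$. By Theorem~\ref{conway} and Proposition~\ref{list}, it is of Mathieu type. For $x\in\Gamma^P$, the sum of the translates $gx$ over $g\in G/P$ lies in $\Gamma^G$ and has product $[G:P]\,(v,x)$ with $v$. Hence $p\mid(v,x)$.

In both cases $v/p$ defines an element of order $p$ in $A_{\Gamma^P}\cong A_{\Gamma_P}$. By Theorem~\ref{shortthm}, after a change of sign if necessary, there are an integer $1\leq j\leq p/2$ and a vector $y\in\Gamma_P^*$ such that
$$-4\leq y^2<0\qquad\mbox{and}\qquad a=\frac jp\,v+y\in\Gamma.$$
The even integer $a^2$ is greater than $y^2$, so $a^2\geq-2$. Also $0<(a,v)=2mj/p\leq m$. Thus $a$ is a wall vector in $(\Gamma_G\oplus\Z v)\otimes\Q$, contradicting Proposition~\ref{pairs}. \qed

\begin{cor}\label{embeddings}
Let $G\subseteq\Co$ be allowed, let $H$ be its normalizer in $O(\Lambda_G)$, and put
$$M=\Lambda_G(-1)\oplus\Z v,\qquad v^2=2m.$$
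The deformation classes of actions with $(L_G(-1),G)\cong(\Lambda_G,G)$ correspond bijectively to the orbits of $O(\Gamma)\times H$ on the primitive embeddings $M\to\Gamma$.
\end{cor}
\pf By Theorem~\ref{thmE}, each pair in Proposition~\ref{pairs} with this group lattice gives a primitive embedding of $M$, unique up to $H$. Conversely, let $M\subseteq\Gamma$ be primitive. As $G$ acts trivially on $A_M$, its action extends to $\Gamma$ by the identity on $M^\perp$. A vector $a\in M$ with $0\leq(a,v)\leq m$ lies in $\Lambda_G(-1)$, because $(M,v)=2m\Z$. This lattice has no roots, so $M$ contains no wall vector. \qed


\section{Symplectic actions on $\Kn$}\label{actions}

We keep the notation of Corollary~\ref{embeddings}. For a primitive embedding of $M$ we put $K=M^\perp=L^G$. It has signature $(3,\rk\Lambda^G-4)$, and $A_K\cong A_{\Lambda_G}\oplus\Z/2m\Z$ as groups.

\subsection{Existence}

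\begin{prop}\label{exist}
Let $G$ be allowed. Then $M$ has a primitive embedding into $\Gamma$ if, and only if, the appropriate condition below holds:
\begin{itemize}
\itemsep0em
\item[] \emph{Mathieu type:} $G$ has no element of order $15$, $14$, $11$ if $m$ is divisible by $5$, $7$, $11$ respectively;
\item[] \emph{type $3$:} $m\equiv1\pmod3$;
\item[] \emph{type $5$:} $m\equiv\pm2\pmod5$.
\end{itemize}
\end{prop}
\pf The lattice $\Lambda_G(-1)$ has a primitive embedding into $\Gamma$ (\cite{Mon-K3n}, proof of Theorem~4.4). Let $T$ be the complement. We have $\Gamma_p\cong\Lambda_p(-1)$, so $T_p\cong(\Lambda^G)_p(-1)$ by Witt's theorem, whichever embedding is chosen. Thus it is necessary that for each $p$,
\begin{equation}\label{local}
\mbox{there is $v_p\in T_p$ with $v_p^2=2m$ and $(v_p,T_p)=\Z_p$.}
\end{equation}
This is also sufficient. Indeed, $T$ has four positive squares, so there is $v\in T\otimes\Q$ of norm $2m$. We may take $v_p=v$ for almost all $p$, and choose $h\in O(T\otimes\A)$ with $h_pv_p=v$. Then $h\Gamma\cong\Gamma$ contains $M$ primitively.

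Condition (\ref{local}) holds if $T_p$ contains a hyperbolic plane, in particular if $\alpha_p(T)\geq3$. For odd $p$, Hensel's lemma shows that it holds precisely when $\overline T_p$ has a nonzero vector of norm $2m$.

Let $G$ be of Mathieu type. As $\Lambda_G\cong N_G$, we also have $T_p\cong(N^G)_p(-1)$. The lattice $N^G$ contains the vectors $(2,0^{23})$ and $(1^{24})$, with Gram matrix $\left(\begin{smallmatrix}2&1\\1&12\end{smallmatrix}\right)$ of determinant $23$. This is a hyperbolic plane over $\Z_2$ and $\Z_3$, and it is anisotropic modulo $5$, $7$ and $11$. For $p\geq13$ the lattice $T_p$ is unimodular. So (\ref{local}) fails exactly when $p\in\{5,7,11\}$, $p\mid m$ and $\alpha_p(T)=2$. By Tables~12--14 of \cite{HM}, $\alpha_p(T)=2$ holds for $p=5$, $7$, $11$ only for the lattices no.~53, 51, 57. The groups with these lattices are those containing an element of order $15$, $14$, $11$ respectively.

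Let $G$ be of type $q$, where $q=3$ or $5$. For type $3$, the lattices are no.~55, 61, 65 and 69 of Table~13. If $p\neq q$ then $\alpha_p(T)\geq4$, except for $p=2$ and lattice no.~65. In that case $T_2$ has an even unimodular summand of rank $2$, which represents twice any unit, and its complement contains a vector whose norm is twice a unit. Adding suitable vectors of the two summands gives an isotropic vector of divisibility one, hence a hyperbolic plane. So only $p=q$ matters.

Let $g\in G$ have Frame shape $3^9/1^3$ or $5^5/1$. The form on $\Lambda^g$ has rank one modulo $q$ and represents $4$, and its restriction to $\Lambda^G$ is nonzero modulo $q$. Therefore $\overline T_q\cong\langle-1\rangle$, and (\ref{local}) says that $-2m$ is a nonzero square modulo $q$. This is the stated congruence. \qed

\subsection{Non-rigid actions}

Here $\rk\Lambda^G\geq5$, so that $K$ is indefinite of rank at least $4$.

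\begin{prop}\label{natural}
Every non-rigid action of a group of Mathieu type is natural.\end{prop}
\pf Let $\Gamma_0=U^3\oplus E_8(-1)^2$ be the K3 lattice. By Proposition~\ref{list}, $\Lambda_G(-1)$ embeds primitively into $\Gamma_0$, with a complement $K_0$ of rank at least $3$. Write $\Gamma=\Gamma_0\oplus U$, and let $v=(1,m)\in U$. This defines a primitive embedding of $M$ with
$$K=K_0\oplus\langle-2m\rangle.$$
The map $\theta$ is already surjective on the subgroup $O(K_0\otimes\A)$ of $O(K\otimes\A)$. By Lemma~\ref{adelic}, every primitive embedding of $M$ is therefore equivalent to an inclusion
$$M\subseteq h\Gamma=h\Gamma_0\oplus U,\qquad h\in O(K_0\otimes\A).$$
Note that $K_0$ itself need not be indefinite.

Now $h\Gamma_0$ is a K3 lattice on which $G$ acts with coinvariant lattice $\Lambda_G(-1)$. This is negative-definite without roots, so the action comes from a symplectic action on a K3 surface $Y$ \cite{Nik-K3}. The pair attached to $(Y^{[n]},G)$ is $(G,v)$ in $H^2(Y,\Z)\oplus U$. We conclude by Corollary~\ref{embeddings}. \qed

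Theorem~\ref{thmA} now follows from Theorem~\ref{conway}, Corollary~\ref{embeddings} and Propositions~\ref{list}, \ref{exist} and~\ref{natural}. For this, note that an element of $M_{23}$ of order $11$, $14$ or $15$ has only four orbits.

\medskip

\noindent{\bf Proof of Theorem~\ref{thmB}:}
Let $G$ be one of the $82$ groups of Mathieu type. By Hashimoto's main theorem \cite{Ha}, a symplectic action on the K3 lattice is determined by the abstract group, except that $Q_8$, $SL_2(3)$, $S_5$, $L_2(7)$ and $A_6$ have two actions each. For the first two groups the two actions have different coinvariant lattices. So Proposition~\ref{natural} gives uniqueness unless $G$ is $S_5$, $L_2(7)$ or $A_6$.

In these three cases $K_0$ has rank $3$, and $A_{K_0}$ has invariant factors $(5,60)$, $(7,28)$ or $(3,60)$. Hence $\alpha_p(K)\geq\alpha_p(K_0)\geq2$ for all $p$ other than $q=5$, $7$ or $3$ respectively. For $S_5$, the lattice $K_0$ contains a vector of norm $4$ (\cite{Ha}, Section~10.3). Uniqueness follows from Lemma~\ref{unique}.

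Let $G$ be one of the $15$ groups of type $3$. By Proposition~\ref{exist}, it occurs precisely when $n\equiv2\pmod3$. Either $\rk K=5$ and $|A_{\Lambda_G}|=3^5$, or $\rk K=4$ and $|A_{\Lambda_G}|=2\cdot3^4$. In both cases $\alpha_p(K)\geq2$ for $p\neq3$, and Lemma~\ref{unique} applies with $q=3$.

For $n=2$ there are $146$ rigid classes (\cite{HM}, Table~9). The total is $97+146=243$. \qed

\begin{prop}[Conjecture~7.2 of \cite{HM}]\label{conj}
For every non-rigid action with $n=2$, one has $\overline O(L^G)=O(A_{L^G})$.
\end{prop}
\pf In \cite{HM} this is verified except for ten lattices of Table~13. For no.~31, 41, 55 and 61 we have $\alpha_p(K)\geq2$ for $p\neq3$, and Lemma~\ref{unique}~(i) applies.

For no.~18, 26, 39, 47, 48 and 54 we have $K=K_0\oplus\langle-2\rangle$, and $\alpha_p(K)\geq2$ for odd $p$. By Lemma~\ref{unique}~(iii), it suffices to find a vector of norm $\equiv8\pmod{16}$ in $K_0\otimes\Z_2$. We read the Jordan components from the genus symbols. For no.~39, 48 and 54 there is an odd component of scale $8$. For no.~18 there is an odd component of scale $2$, and we double a generator. For no.~26 and 47 there is a summand $\langle4u_1\rangle\oplus\langle4u_2\rangle\oplus\langle4u_3\rangle$ with odd $u_i$. Two of the $u_i$ are congruent modulo $4$, and we add the corresponding generators. \qed

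\subsection{Rigid actions}

Now $\rk\Lambda^G=4$. The lattice $K$ is positive-definite of rank $3$ and determinant $2\Delta$. By Lemma~\ref{adelic}, its genus depends only on $M$.

Let $C(K)=C^+(K)\oplus C^-(K)$ be the Clifford algebra of $Q(x)=x^2/2$. Then $\mathcal O=C^+(K)$ is an order of reduced discriminant $\Delta$ in a definite quaternion algebra $B$, and $SO(K\otimes\Q)=B^\times/\Q^\times$. The numbers $e_p$ are the Eichler symbols of $\mathcal O$ (\cite{Vo}, Chapters~22 and~24). Eichler's mass formula, which holds for arbitrary orders (\cite{Vo}, Theorem~26.1.5), states that
\begin{equation}\label{eichler}
\sum_{[I]}\frac1{[\mathcal O_I^\times:\{\pm1\}]}=\frac{\Delta}{12}\prod_{p\mid\Delta}\frac{1-p^{-2}}{1-e_p\,p^{-1}}.
\end{equation}
Here $[I]$ runs over the classes of locally principal right ideals, and $\mathcal O_I$ is the left order of $I$. For the first part of the next lemma, compare \cite{MP}, Section~2.

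\begin{lem}\label{clifford}
The elements of determinant $1$ in $O_0(K_p)$ form the image of $\mathcal O_p^\times$. There is an element of determinant $-1$ if, and only if, $Q$ is nonzero modulo $p$.
\end{lem}
\pf We identify $O_0(K_p)$ with the pointwise stabilizer of $M$ in $O(\Gamma_p)$. Since $K$ is primitive, $C(K_p)=C(K\otimes\Q_p)\cap C(\Gamma_p)$.

Conjugation by $u\in\mathcal O_p^\times$ fixes $M$, and it preserves both $K\otimes\Q_p$ and $C(\Gamma_p)$. Hence it preserves $\Gamma_p$. Conversely, $C(\Gamma_p)$ is an Azumaya algebra over $\Z_p$, so each isometry of $\Gamma_p$ is given by twisted conjugation with a homogeneous unit $u$. The parity of $u$ is given by the determinant. If the isometry fixes $M$, then $u$ is a scalar multiple of a product of vectors of $K\otimes\Q_p$. So $u$ and $u^{-1}$ lie in $C(K_p)$. This proves the first statement.

If $Q\equiv0\pmod p$, then $C(K_p)/pC(K_p)$ is an exterior algebra, which has no odd units. Otherwise $O_0(K_p)$ contains the reflection in a vector $x$ with $Q(x)\in\Z_p^\times$. \qed

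\noindent{\bf Proof of Theorem~\ref{thmC}:}
We count each orbit with the reciprocal of the order of its stabilizer. By Lemmas~\ref{adelic} and~\ref{clifford}, the set $\mathcal L$ consists of $2^t$ orbits under $SO(K\otimes\A)$. They are permuted transitively by the central elements $(\pm1)_p$ of $O(K\otimes\A)$. On each of them, the $SO(K\otimes\Q)$-orbits are the double cosets
$$B^\times\backslash(B\otimes\A)^\times/\textstyle\prod_p\mathcal O_p^\times,$$
that is, the ideal classes of $\mathcal O$, with the weights appearing in (\ref{eichler}).

By Corollary~\ref{embeddings}, the deformation classes are obtained from these $2^t$ copies of the class set by passing to $O(K\otimes\Q)$ and then dividing by $H$. This divides the weighted count by $2|H|$. The stabilizer of an embedding in $O(\Gamma)\times H$ is the normalizer of $G$ in the stabilizer $O_0(L)$ of $v$, so it has order $w(X,G)$. The formula follows.

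There are only finitely many allowed groups, and $A_7$ occurs for every $n$. We have $1\leq w(X,G)\leq48|H|$. Every prime counted by $t$ divides $\det\Lambda_G$, and the product over $p$ is $n^{o(1)}$. Together with Theorem~\ref{thmB}, this proves the last assertion. \qed

\noindent{\bf Example:} Let $G=L_2(11)$, so that $\det\Lambda_G=121$ and $|H|=15840$, and assume $11\nmid m$. Then $t=0$, $e_{11}=0$, and $e_p=1$ for $p\mid m$. Hence
$$\sum\frac1{w(X,G)}=\frac m{3168}\prod_{p\mid m}\Bigl(1+\frac1p\Bigr).$$
For $n=2$, Table~9 of \cite{HM} lists two classes, with $w=660\cdot8$ and $w=660\cdot12$. Indeed $\frac1{5280}+\frac1{7920}=\frac1{3168}$.


\section{Non-symplectic actions}\label{nonsymp}

We prove Theorem~\ref{thmD}. Let $\mu$ be the least common multiple of the orders of the finite subgroups of $GL_{24}(\Z)$. By Minkowski's bound it is finite, and its prime divisors are the primes $p\leq23$. We take for $N_0$ a sufficiently high power of $\mu$.

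Condition (iii) implies (ii), by Theorem~\ref{thmA} and by passing from $Y$ to $Y^{[k]}$. Clearly (ii) implies (i). So let $G$ act faithfully on $X$ of type $\Kn$, where $N_0\mid m$. If $G$ is symplectic, then (iii) follows from Theorem~\ref{thmA}, because $3\cdot5\cdot7\cdot11$ divides $m$.

We may therefore assume that $G$ acts on the $2$-form $\sigma$ by a character $\chi\neq1$. We will show that $G$ acts on a K3 surface. Let $\omega$ be an invariant K\"ahler class. As $n\geq3$, the action on $L$ extends uniquely to $\Gamma$, and $gv=\varepsilon(g)v$ for a character $\varepsilon:G\to\{\pm1\}$.

Decompose $\Gamma\otimes\Q$ into rational isotypic components. Let $R$ be the primitive sublattice spanned by all components other than those of $1$ and $\chi$, and let $E\ni v$ be the $\varepsilon$-eigenlattice. The projections onto isotypic components lie in $|G|^{-1}\Z[G]$. Hence $A_R$ and $A_E$ are annihilated by $\mu$, and $|\det R|\leq\mu^{24}$. The lattice $R$ is orthogonal to $\omega$ and $\sigma$. So $R\cap v^\perp$ is negative-definite, and by Theorem~\ref{torelli},
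\begin{equation}\label{nowall}
(R+\Z v)\otimes\Q\ \mbox{ contains no wall vector.}
\end{equation}
By Minkowski's second theorem there is a constant $\kappa$, depending only on $\mu$, which bounds the covering radius of every Euclidean lattice of rank at most $24$, determinant at most $\mu^{24}$ and minimum at least~$1$.

\paragraph{Step 1.} \emph{We have $\varepsilon=1$ or $\varepsilon=\chi$.}
Otherwise $v\in R$. The form $\|x\|^2=(x,v)^2/m-x^2$ on $R$ is positive-definite of determinant $|\det R|$, and $|x^2|\leq\|x\|^2$. If some nonzero $x\in R$ has $\|x\|<1$, then $x^2=0$ and $0<(x,v)^2<m$. So $x$ or $-x$ is a wall vector.

If there is no such $x$, choose $a\in R$ with $\|a-v/4\|\leq\kappa$. Then $a^2=m/8+O(\sqrt m)$ and $(a,v)=m/2+O(\sqrt m)$, with constants depending only on $\kappa$. Since $m\geq N_0$ is large, $a^2>0$ and $0<(a,v)<m$. As $v$ is primitive, $a\notin\Q v$, so $a$ is a wall vector. Both cases contradict (\ref{nowall}).

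\paragraph{Step 2.} \emph{$R$ has no roots, and $R\oplus\Z v$ is primitive.}
By Step~1, $R\subseteq v^\perp$. A root of $R$ would be a wall vector. If $R\oplus\Z v$ is not primitive, then $\Gamma$ contains a vector $a=v/p+y$, where $p$ is a prime and $y\in R^*$ has order $p$ in $A_R$. Thus $p\leq23$, and we may assume $-\kappa^2\leq y^2<0$. Then $a^2\geq2m/23^2-\kappa^2>0$ and $0<(a,v)\leq m$, contradicting (\ref{nowall}).

\paragraph{Step 3.} \emph{There is a nonzero isotropic $u\in E$ such that $R\oplus\Z u$ is primitive.}
Write $(v,E)=d\Z$. Then $d\mid\mu$, because $v/d$ has order $d$ in $A_E$. Choose $w\in E$ with $(v,w)=d$. For $p\leq23$ we have $pd^2\mid m$, so by Hensel's lemma the equation
$$\tfrac12(v+xw)^2=m+dx+\tfrac12w^2x^2=0$$
has a solution $x\in p\Z_p$. Thus $E_p$ contains an isotropic vector $u_p\equiv v\pmod p$.

The vectors $v$, $\omega$, ${\rm Re}\,\sigma$, ${\rm Im}\,\sigma$ span a maximal positive-definite subspace. So $E$ has two positive squares if $\varepsilon=1$, and three if $\varepsilon=\chi$. If $E$ had rank $2$, every prime dividing $2\det E$ would split in the imaginary quadratic field $\Q(\sqrt{-\det E})$. This is impossible, since some prime ramifies.

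Hence $\rk E\geq3$. As $E_p$ is unimodular for $p>23$, it follows that $E$ is isotropic at all finite primes. It is also indefinite: by Hilbert reciprocity if its rank is $3$, and by the count of positive squares otherwise. By the Hasse--Minkowski theorem, the quadric of $E$ has a rational point, and it therefore satisfies weak approximation.

We obtain a primitive isotropic $u\in E$ which is proportional to $v$ modulo $p$ for every $p\leq23$. At these primes $R\oplus\Z u$ is primitive by Step~2. At the other primes it is primitive because $R_p$ is unimodular.

\paragraph{Step 4.} \emph{$G$ acts faithfully on a K3 surface.}
The group $G$ acts on the K3 lattice $\Gamma_0=u^\perp/\Z u$. Rationally, $\Gamma$ is the sum of $\Gamma_0$ and a hyperbolic plane on which $G$ acts by $\varepsilon$. So $G$ acts on a maximal positive-definite subspace of $\Gamma_0\otimes\R$ with character $1+\chi+\bar\chi$. An element acting trivially on $\Gamma_0$ lies in $\ker\chi\subseteq\ker\varepsilon$, and hence acts trivially on $\Gamma$. Thus the action is faithful.

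Choose a very general positive vector $\omega'\in\Gamma_0^G\otimes\R$ and a very general period $\sigma'$ in the $\chi$-eigenspace of $\Gamma_0\otimes\C$. The vectors of $\Gamma_0$ orthogonal to both are those with no component of type $1$ or $\chi$. By Step~3 they form the image of $R$, which has no roots. By the surjectivity of the period map, there is a marked K3 surface with period $\sigma'$ and K\"ahler class $\omega'$. By the Torelli theorem for K3 surfaces, $G$ acts on it. This completes the proof of Theorem~\ref{thmD}. \qed


\end{document}
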